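\documentclass[10pt]{amsart}
\usepackage{amssymb}
\usepackage{amsmath}
\usepackage{hyperref}
\usepackage[utf8]{inputenc}

\newcommand{\Z}{\mathbb{Z}}
\newcommand{\Q}{\mathbb{Q}}
\newcommand{\R}{\mathbb{R}}
\newcommand{\C}{\mathbb{C}}
\newcommand{\F}{\mathbb{F}}
\newcommand{\bbP}{\mathbb{P}}
\newcommand{\A}{\mathbb{A}}
\newcommand{\cH}{\mathcal{H}}
\newcommand{\cO}{\mathcal{O}}
\newcommand{\bt}{\mathbf{t}}
\newcommand{\val}{\mathrm{val}}
\newcommand{\Berk}{\mathrm{Berk}}
\newcommand{\Gal}{\mathrm{Gal}}
\newcommand{\Spec}{\mathrm{Spec}\,}

\theoremstyle{plain}
\newtheorem{thm}{Theorem}[section]
\newtheorem{prop}[thm]{Proposition}
\newtheorem{lmm}[thm]{Lemma}
\newtheorem{cor}[thm]{Corollary}
\theoremstyle{definition}
\newtheorem{rk}[thm]{Remark}
\newtheorem{ex}[thm]{Example}

\begin{document}

\title[Small points of bounded ramification]{Small points of bounded ramification and a converse to equidistribution}
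\author{Claude}
\date{Autonomous unpublished manuscript}


\begin{abstract}
Let $\phi$ be an endomorphism of $\bbP^N$ of degree at least $2$ over a number field $K$, and let $v$ be a finite place. We prove that the points of arbitrarily small positive canonical height that are unramified at $v$ are Zariski dense if and only if every point of the Berkovich Julia set of $\phi$ at $v$ is unramified. The same holds for any prescribed bound on the ramification indices. Nothing is assumed about the reduction of $\phi$, its critical locus or the residue characteristic. Equidistribution is therefore the only obstruction to the density of such points. As a consequence, we determine all rational functions for which the maximal extension of $K$ unramified at $v$ has the Bogomolov property. We also solve the corresponding problem for abelian varieties. This completes the qualitative results of Gubler, Pottmeyer, and Plessis and Sahoo.
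\end{abstract}

\maketitle

\section{Introduction}

Let $K$ be a number field with algebraic closure $\bar{K}$. Consider a projective variety $V/K$, an ample line bundle $\mathcal{L}$ on $V$ and a $K$-endomorphism $\phi$ with $\phi^*\mathcal{L}\simeq \mathcal{L}^{\otimes d}$, where $d\geq 2$. Call and Silverman \cite{CS93} attached to these data a canonical height $\hat{h}: V(\bar{K})\to\R_{\geq 0}$. It differs from a Weil height for $\mathcal{L}$ by a bounded function, it satisfies $\hat{h}\circ\phi=d\hat{h}$, and its zeros are the preperiodic points. We write $\hat{h}_\phi$ for it when $(V,\mathcal{L})=(\bbP^N,\cO(1))$, and $\hat{h}_\mathcal{L}$ when it is the N\'eron-Tate height of an abelian variety.

For an algebraic extension $L/K$, one says that $V(L)$ has the \textit{Bogomolov property} if the positive values of $\hat{h}$ on $V(L)$ do not accumulate at $0$. It has the \textit{strong Bogomolov property} if, moreover, only finitely many of its points are preperiodic \cite{FM15}.

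Three fields have received most of the attention. For the field of totally real numbers, Pottmeyer \cite{P13} determined the rational functions for which the Bogomolov property holds, and showed that it is equivalent to the strong one. The maximal abelian extension of $K$ is treated in a recent preprint of Ferraguti and Pagano \cite{FP26}. The third field is $K^{nr,v}$, the largest extension of $K$ unramified at a given finite place $v$. Plessis and Sahoo \cite{PS25} asked what happens in this case and found sufficient conditions for the Bogomolov property, both for rational functions and for abelian varieties. Our purpose is to give necessary and sufficient ones.

Throughout, $v$ is a finite place of $K$ above the rational prime $p$, normalized by $|p|=1/p$.

\subsection{Endomorphisms of projective space}

Let $\phi$ be a $K$-endomorphism of $\bbP^N$ of degree $d\geq 2$. Its \textit{Julia set} $J_\phi$ is the support of its equilibrium measure on the Berkovich space $\bbP^N_\Berk$ over $K_v$. Each $\zeta\in\bbP^N_\Berk$ has a completed residue field $\cH(\zeta)$, and hence a ramification index
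\[ e(\zeta)=\left[\,|\cH(\zeta)^\times| : |K_v^\times|\,\right]\in\Z_{\geq 1}\cup\{\infty\}. \]
By Yuan's equidistribution theorem \cite{Y08}, the Galois orbits of generic points of small height accumulate at every point of $J_\phi$. These points are thus at least as ramified as the Julia set. Our main result is the converse.

Let $\Sigma$ be a finite set of positive integers containing all divisors of its elements. We say that $P\in\bbP^N(\bar{K})$ has \textit{ramification in $\Sigma$} if $e_w(K(P)\vert K)\in\Sigma$ for every place $w$ of $K(P)$ above $v$. For $\Sigma=\{1\}$, this means that $P\in\bbP^N(K^{nr,v})$. Other choices of $\Sigma$ bound the maximum of these indices, as in \cite{P15}, or their least common multiple, as in \cite{PS25}.

\begin{thm} \label{thm main}
Let $\phi$ be a $K$-endomorphism of $\bbP^N$ of degree at least $2$, and let $\Sigma$ be as above. The following assertions are equivalent.
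\begin{enumerate}
\item For every $\varepsilon>0$, the points $P$ with ramification in $\Sigma$ and $\hat{h}_\phi(P)<\varepsilon$ are Zariski dense.
\item For every $\varepsilon>0$, the points $P$ with ramification in $\Sigma$ and $0<\hat{h}_\phi(P)<\varepsilon$ are Zariski dense.
\item We have $e(\zeta)\in\Sigma$ for all $\zeta\in J_\phi$.
\end{enumerate}
\end{thm}

The substance of the theorem is the implication $(3)\Rightarrow(2)$. It produces algebraic points \textit{all} of whose conjugates satisfy a local condition. On curves, statements of this kind belong to the Fekete-Szeg\H{o} theory with local rationality conditions, developed by Rumely \cite{R13}. We know of no such theory in higher dimension, and our proof does not use it.

\begin{rk}
The obvious source of small points is the backward orbit of an algebraic point, and it does not suffice. If $p$ is odd, the polynomial $X^p+1$ has good reduction at $p$, so $(3)$ holds with $\Sigma=\{1\}$. Yet no point has two preimages in $\Q_p^{nr}$, because their ratio would be a primitive $p$-th root of unity. A second difficulty is that we have no control over the position of the postcritical set with respect to $J_\phi$.
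\end{rk}

\subsection{Rational functions}

Plessis and Sahoo proved that $\bbP^1(K^{nr,v})$ has the strong Bogomolov property relative to $\hat{h}_\phi$ whenever some seminorm $\zeta\in J_\phi\setminus\{\infty\}$ satisfies $\zeta(X)\notin|K_v|$ \cite[Theorem 4.1]{PS25}. Before that, Pottmeyer had treated Latt\`es maps \cite{P15}. Taking $N=1$ and $\Sigma=\{1\}$ in Theorem \ref{thm main}, we see that their condition becomes necessary once $X$ is replaced by an arbitrary polynomial.

\begin{cor} \label{cor line}
For $\phi\in K(X)$ of degree at least $2$, the following assertions are equivalent.
\begin{enumerate}
\item $\bbP^1(K^{nr,v})$ has the strong Bogomolov property relative to $\hat{h}_\phi$.
\item $\bbP^1(K^{nr,v})$ has the Bogomolov property relative to $\hat{h}_\phi$.
\item There are $\zeta\in J_\phi\setminus\{\infty\}$ and $f\in K[X]$ such that $\zeta(f)\notin|K_v|$.
\end{enumerate}
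\end{cor}

For polynomials, \cite{PS25} gives a sufficient condition on the Newton polygon of $\phi(X)-X$. The complete answer can also be stated without Berkovich spaces.

\begin{thm} \label{thm poly}
Let $\phi\in K[X]$ have degree at least $2$. Then $\bbP^1(K^{nr,v})$ fails to have the Bogomolov property relative to $\hat{h}_\phi$ if and only if at least one of the following holds:
\begin{enumerate}
\item[(a)] $\phi$ is conjugate, by an affine map defined over $K_v^{nr}$, to a polynomial with good reduction;
\item[(b)] every periodic point of $\phi$ belongs to $\bbP^1(K^{nr,v})$.
\end{enumerate}
\end{thm}

\begin{ex}
Let $p$ be odd and let $\phi(X)=X^2+c$. If $|c|\leq 1$, then (a) holds. If $|c|>1$, then $\phi$ does not have potentially good reduction. Its finite periodic points are then the fixed points of compositions of the contractions $x\mapsto\pm\sqrt{x-c}$ of the disc $|x|\leq|c|^{1/2}$. They lie in $K_v(\sqrt{-c})$ and have absolute value $|c|^{1/2}$. So the Bogomolov property holds exactly when $\mathrm{ord}_v(c)$ is negative and odd.
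\end{ex}

\subsection{Abelian varieties}

Let $A/K$ be an abelian variety. Gubler \cite{G07} showed that $A(K^{nr,v})$ has the strong Bogomolov property if $A$ is totally degenerate at $v$. Plessis and Sahoo \cite[Theorem 1.2]{PS25} obtained the Bogomolov property when each geometric simple factor of $A$ is degenerate above $v$, and observed that the converse holds after a finite extension of $K$. Pottmeyer \cite{P15} studied the different reduction types of elliptic curves. Over $K$ itself, the exact condition is that of N\'eron, Ogg and Shafarevich, and potentially good reduction is allowed.

\begin{thm} \label{thm abel}
Let $\mathcal{L}$ be a symmetric ample line bundle on $A$. The following assertions are equivalent.
\begin{enumerate}
\item $A(K^{nr,v})$ has the strong Bogomolov property relative to $\hat{h}_\mathcal{L}$.
\item $A(K^{nr,v})$ has the Bogomolov property relative to $\hat{h}_\mathcal{L}$.
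\item The torsion subgroup of $A(K^{nr,v})$ is finite.
\item No non-zero abelian subvariety of $A$ defined over $K$ has good reduction at $v$.
\end{enumerate}
\end{thm}

\begin{rk}
All these results are qualitative, and they do not improve the known bounds towards Lehmer's conjecture. We also leave open the analogue of Theorem \ref{thm main} for an arbitrary polarized variety: the construction of Subsection \ref{ss heights} modifies the homogeneous coordinates of a point one at a time.
\end{rk}

\section{The equilibrium measure}

This section proves the easy half of Theorem \ref{thm main}. It then selects a point of $J_\phi$ whose backward orbit approaches a given hypersurface only slowly.

We write $\|\cdot\|$ for the maximum norm of a vector, or of the coefficients of a form. We fix a lift $F=(F_0,\dots,F_N)$ of $\phi$ by forms of degree $d$ with coefficients in $\cO_K$. By the Nullstellensatz, there is $c_F\in(0,1]$ such that
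\begin{equation} \label{eq null}
c_F\|x\|^d\leq\|F(x)\|\leq\|x\|^d
\end{equation}
for every vector $x$ over any valued extension of $K_v$. Recall that the chordal distance is
\[ \mathrm{dist}([x],[x'])=\frac{\|x\wedge x'\|}{\|x\|\,\|x'\|}. \]
It follows from \eqref{eq null} that $\phi$ is $c_F^{-1}$-Lipschitz for this distance.

\subsection{Basic properties} \label{ss basic}

A point $\zeta\in\bbP^N_\Berk$ has a tautological representative in $\bbP^N(\cH(\zeta))$. Conversely, every point of $\bbP^N$ over a valued extension of $K_v$ induces a point of $\bbP^N_\Berk$. The Gauss point $\zeta_G$ is characterized by $|Q(x)|=\|Q\|\,\|x\|^{\deg Q}$ for all forms $Q$ over $K_v$, where $[x]$ represents $\zeta_G$.

Let $f$ be a continuous real function on $\bbP^N_\Berk$. We define $\phi_*f(\zeta)$ as the sum of the values of $f$ at the $d^N$ preimages, counted with multiplicity, of the tautological representative of $\zeta$. The function $\phi_*f$ is continuous. Indeed, by the density of model functions, it is enough to consider
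\[ f=\log\max_i|Q_i|-\log\max_i|Q'_i|, \]
where $(Q_i)$ and $(Q_i')$ are families of forms of the same degree, neither having a common zero. Then $\phi_*f$ is of the same shape, the new families being the coefficients of the norms under $\phi$ of $\sum_i T_iQ_i$ and $\sum_i T_iQ_i'$.

The semipositive metrics on $\cO(1)$ with potentials $g_j=d^{-j}\log\|F^j\|$ converge to a metric with potential $g$, and $\sup|g-g_j|=O(d^{-j})$. Their Chambert-Loir measures $\mu_j$ converge weakly to the equilibrium measure $\mu_\phi$ \cite{CL06}, and $\int f\,d\mu_j=d^{-Nj}\phi^j_*f(\zeta_G)$. Hence
\begin{equation} \label{eq trace}
\int\phi_*f\,d\mu_\phi=d^N\int f\,d\mu_\phi .
\end{equation}

\begin{lmm} \label{lmm invariance}
We have $\phi^{-1}(J_\phi)\subset J_\phi$.
\end{lmm}

\begin{proof}
If $\zeta\notin J_\phi$, choose a continuous $f\geq 0$ that vanishes on $J_\phi$ but not at $\zeta$. The continuous function $\phi_*f\geq 0$ has integral zero by \eqref{eq trace}, and it is positive at $\phi(\zeta)$. So $\phi(\zeta)\notin J_\phi$.
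\end{proof}

\begin{lmm} \label{lmm easy}
In Theorem \ref{thm main}, assertion $(1)$ implies $(3)$.
\end{lmm}

\begin{proof}
The index $e(\zeta)$ divides an integer $e$ if and only if, for every form $Q$ over $K_v$, the continuous function $|Q|/\|X\|^{\deg Q}$ sends $\zeta$ into the closed set $|K_v|^{1/e}$. As $\Sigma$ is finite and stable under taking divisors, the set $Z=\{\zeta : e(\zeta)\in\Sigma\}$ is closed.

There are only countably many subvarieties of $\bbP^N_K$. So $(1)$ provides a generic sequence of points with ramification in $\Sigma$ whose canonical height tends to $0$. Their Galois orbits lie in $Z$ and equidistribute towards $\mu_\phi$ \cite{Y08}. Thus $J_\phi\subset Z$.
\end{proof}

\subsection{Backward orbits and hypersurfaces}

Let $\Delta$ be a form over $K_v$ of degree $\delta\geq 1$ with $\|\Delta\|=1$, and put
\[ \psi=-\log_p\left(|\Delta|/\|X\|^\delta\right):\bbP^N_\Berk\to[0,\infty]. \]
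The key estimate \eqref{eq tail} below is a non-archimedean counterpart of the exponential estimates of Dinh, Nguy\^en and Sibony \cite{DNS10}.

\begin{prop} \label{prop orbit}
There are $\xi\in J_\phi$ and $C>0$ such that $\psi(\xi')\leq C(j+1)$ for all $j\geq 0$ and all $\xi'\in\phi^{-j}(\xi)$.
\end{prop}

\begin{proof}
We first find an integer $c\geq 1$ such that $\psi\leq cj$ on $\phi^{-j}(\zeta_G)$ for all $j$. Represent a point of this fibre by a vector $x$ of norm $1$ over an algebraically closed valued field. We may assume that $|\Delta(x)|<1$. Choose a vector $u$ with $\|u\|=|\Delta(u)|=1$. The polynomial $\Delta(x+Tu)$ has a root $T$ with $|T|^\delta\leq|\Delta(x)|$. So $\Delta$ has a zero $[z]$ at distance at most $|\Delta(x)|^{1/\delta}$ from $[x]$.

Now $\phi^j(\{\Delta=0\})$ lies in the zero set of a form $Q$ over $K_v$ with $\|Q\|=1$, whereas $\phi^j([x])$ represents $\zeta_G$. Therefore $\phi^j([x])$ and $\phi^j([z])$ are at distance $1$. This gives $c_F^j\leq|\Delta(x)|^{1/\delta}$, as required.

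For an integer $s\geq 0$, set
\[ \chi_s=\min\{\psi,s+1\}-\min\{\psi,s\}. \]
This continuous function has values in $[0,1]$. It vanishes where $\psi\leq s$ and equals $1$ where $\psi\geq s+1$. Moreover, $(\log p)\chi_s=u_s-u_{s+1}$, where $u_s=\log\max\{|\Delta|,|p^s|\,\|X\|^\delta\}$ is the potential of a semipositive metric on $\cO(\delta)$. Write $\omega_u$ for the curvature of a potential $u$. Integration by parts \cite[\S 1.3]{CL11} yields
\[ (\log p)\int\chi_s\,d(\mu_\phi-\mu_j)=\sum_{i=0}^{N-1}\int(g-g_j)\,(\omega_{u_s}-\omega_{u_{s+1}})\wedge\omega_g^i\wedge\omega_{g_j}^{N-1-i}. \]
The right-hand side is at most $2N\delta\sup|g-g_j|$, whatever $s$ is. As $\chi_{cj}$ vanishes on the support of $\mu_j$, we obtain
\begin{equation} \label{eq tail}
\int\chi_{cj}\,d\mu_\phi\leq C'd^{-j}
\end{equation}
with $C'$ independent of $j$.

Fix an integer $j_0$ and let $f_j=\chi_{c((N+1)j+j_0)}$. By \eqref{eq trace} and \eqref{eq tail},
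\[ \int\sum_{j\geq 0}\phi^j_*f_j\,d\mu_\phi\leq C'd^{-j_0}\sum_{j\geq 0}d^{-j}<1 \]
if $j_0$ is large. Hence some $\xi\in J_\phi$ satisfies $\phi^j_*f_j(\xi)<1$ for all $j$. For $\xi'\in\phi^{-j}(\xi)$, we get $f_j(\xi')<1$, that is, $\psi(\xi')<c((N+1)j+j_0)+1$.
\end{proof}

\section{Three lemmas on finitely generated fields} \label{s fg}

When the reduction of $\phi$ is inseparable, the preimages of a transcendental point can have ramification index one although those of the nearby algebraic points do not. We shall therefore take preimages over a finitely generated field and specialize afterwards. This section contains the three tools required, and involves no dynamics.

For a tuple $\bt=(t_1,\dots,t_M)$ of indeterminates, possibly empty, we endow $K(\bt)$ with the Gauss absolute value extending $|\cdot|$. Its value group is $|K_v^\times|$. We denote by $h$ the absolute logarithmic Weil height. For a homomorphism $\rho$ from a ring containing $\bt$ to $\bar{K}$, we put $h(\rho\bt)=h([1:\rho t_1:\dots:\rho t_M])$.

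\subsection{Approximation}

\begin{lmm} \label{lmm approx}
Let $\cH$ be a complete discretely valued extension of $K_v$, let $b_0,\dots,b_N\in\cO_\cH$, and let $k\geq 1$. There are subfields $K(\bt)\subset E_0\subset\cH$ with the following properties.
\begin{enumerate}
\item $\cH$ induces the Gauss absolute value on $K(\bt)$. The extension $E_0/K(\bt)$ is finite, and this absolute value has only one extension to $E_0$.
\item Let $S$ be the integral closure of $\cO_K[\bt]$ in $E_0$. There are $u,a_0,\dots,a_N\in S$ such that $|u|=1$ and $|a_i-ub_i|\leq p^{-k}$ for all $i$.
\end{enumerate}
\end{lmm}

\begin{proof}
Let $\kappa$ be the residue field of $\cH$. It need not be perfect or finitely generated. By Cohen's structure theorem \cite[\S 29]{M86}, $\cO_\cH$ is finite over a complete discrete valuation ring $W$ with uniformizer $p$ and residue field $\kappa$. Let $(\beta_j)$ be a family in $W$ lifting a $p$-basis of $\kappa$.

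Take a finite subset of $W$ and an integer $r\geq 1$. The subring of $W$ generated by the $\beta_j$ and the $p^r$-th powers maps onto $\kappa$, hence onto $W/p^rW$. Modulo $p^r$, the given elements are thus polynomials over $\Z$ in finitely many $\beta_j$ and finitely many $w_l^{p^r}$, with $w_l\in W$. Let $\kappa_0$ be the field generated by the residues of these $\beta_j$ and $w_l$. The residues of these $\beta_j$ are $p$-independent in $\kappa_0$, so they extend to a $p$-basis of $\kappa_0$. This is a separating transcendence basis of $\kappa_0/\F_p$ \cite[\S 26]{M86}.

Lift this basis to a tuple $\bt$ in $W$ containing the $\beta_j$ in question. By Hensel's lemma, each $w_l$ is congruent modulo $p$ to some $w_l'\in W$ that is algebraic over $\Q(\bt)$. Then $w_l^{p^r}\equiv (w_l')^{p^r}$ modulo $p^r$. So the given elements of $W$ are congruent modulo $p^r$ to elements algebraic over $\Q(\bt)$. The residues of the $t_i$ are algebraically independent, so the absolute value induced on $K(\bt)$ is the Gauss one.

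Apply this, with $r$ large, to the coefficients of the minimal polynomials of the $b_i$ over $W$. By Hensel's lemma again, we get elements $b_i'\in\cO_\cH$, algebraic over $K(\bt)$, with $|b_i'-b_i|\leq p^{-k}$.

Let $\mathcal{K}$ be the closure of $K(\bt)$ in $\cH$. By Krasner's lemma, $\mathcal{K}(b_0',\dots,b_N')=\mathcal{K}(\alpha)$ for some $\alpha$ whose minimal polynomial over $\mathcal{K}$ has coefficients in $K(\bt)$. The field $E_0=K(\bt,\alpha)$ satisfies $(1)$ and is dense in $\mathcal{K}(\alpha)$. By $(1)$, its valuation ring is the integral closure of that of $K(\bt)$. It therefore consists of the fractions $a/u$ with $a\in S$, $u\in\cO_K[\bt]$ and $|u|=1$. Approximating the $b_i'$ by such fractions with a common denominator gives $(2)$.
\end{proof}

\subsection{Lowering the height} \label{ss heights}

We know nothing about the size of the elements $a_i$ above. The next lemma replaces them by nearby elements whose height depends only on the required precision. Reducing a split polynomial modulo a high power of $p$ is an idea used by Bombieri and Zannier \cite{BZ01}. The treatment of the leading coefficients goes back to Fekete and Szeg\H{o} \cite{FS55}.

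\begin{lmm} \label{lmm height}
Let $S\subset\cO_\cH$ be as in Lemma \ref{lmm approx}, let $a\in S$ and let $k\geq 1$ be an integer. There are a non-constant monic polynomial $G\in S[Y]$ and $\eta>0$ such that:
\begin{enumerate}
\item every root $y$ of $G$ lies in an unramified extension of $\cH$ and satisfies $|y-a|\leq p^{-k}$;
\item if $\rho:S\to\bar{K}$ is a homomorphism with $h(\rho\bt)\leq\eta$, then every root of $\rho G$ has height at most $k\log p+2$.
\end{enumerate}
\end{lmm}

\begin{proof}
Let $\omega_1=1,\omega_2,\dots,\omega_s$ generate the finite $\Z[\bt]$-module $S$. Choose an integer $c\geq 1$ such that each $a\omega_l$ is a combination of these generators with coefficients of degree at most $c$. Let $S_j$ be the group generated by the elements $\bt^I\omega_l$ with $|I|\leq cj$. There are at most $s(cj+1)^M$ such elements, and $aS_j\subset S_{j+1}$.

The $\omega_l$ are integral over $\Z[\bt]$, so there is $C_0$ such that $h([\rho\omega_1:\dots:\rho\omega_s])\leq C_0$ whenever $h(\rho\bt)\leq 1$. Fix an integer $j_0\geq\max\{1,4C_0\}$ such that $ps(cj+1)^M\leq 2^j$ for all $j>j_0$. Let $m>j_0+1$ be a power of $p$ so large that $p^{kj_0+1}$ divides $\binom{m}{j}$ for $1\leq j\leq j_0$. We look for $G$ in the form
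\begin{align*}
G(Y)&=(Y-a)^m-p^{k(m-1)}(Y-a)+\sum_{j=1}^m p^{kj+1}s_j(Y-a)^{m-j}\\
&=Y^m+\sum_{j=1}^m\gamma_jY^{m-j},
\end{align*}
with $s_j\in S_j$. Whatever the $s_j$ are,
\[ p^{-km}G(a+p^kZ)=Z^m-Z+p\sum_{j=1}^m s_jZ^{m-j}. \]
This polynomial is monic and has separable reduction, which proves $(1)$.

Note that $\gamma_j\in S_j$, and that $\gamma_j-p^{kj+1}s_j$ depends only on $s_1,\dots,s_{j-1}$. We choose the $s_j$ successively. For $j\leq j_0$, the divisibility of the binomial coefficients allows us, by induction, to take $p^{kj+1}s_j\in p^{kj_0+1}S_j$ so that $\gamma_j=0$. For $j>j_0$, we take $s_j$ so that $\gamma_j$ is a combination of the generators of $S_j$ with integer coefficients in $[0,p^{kj+1})$.

Let $y$ be a root of $\rho G$. At a place $w$ of a large enough number field, put $T_w=\max\{1,|\rho t_1|_w,\dots,|\rho t_M|_w\}$ and $\Omega_w=\max_l|\rho\omega_l|_w\geq 1$. Recall that $|y|_w\leq\max_j|\rho\gamma_j|_w^{1/j}$ if $w$ is finite, and that $|y|_w$ is at most twice this maximum otherwise. Our choices give
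\[ \max\{1,|y|_w\}\leq\begin{cases} T_w^c\,\Omega_w^{1/j_0} & \text{if $w$ is finite,}\\ 4p^k\,T_w^c\,\Omega_w^{1/j_0} & \text{if $w$ is archimedean.}\end{cases} \]
Set $\eta=1/(4c)$. If $h(\rho\bt)\leq\eta$, we get $h(y)\leq k\log p+\log 4+1/4+1/4$, whence $(2)$.
\end{proof}

\subsection{Specialization}

Fixing the value of $\bt$ may create wild ramification. Instead, we impose equations $t_i^m=f_i$, where the $f_i$ are general functions on the cover under consideration.

\begin{lmm} \label{lmm spec}
Let $E$ be a finite extension of $K(\bt)$. Assume that every extension to $E$ of the Gauss absolute value has ramification index in $\Sigma$. Let $\cO$ be the local ring of $\cO_K$ at $v$, let $B$ be the integral closure of $\cO[\bt]$ in $E$, and let $q\in B\setminus\{0\}$. For every $\eta>0$, there are a finite extension $L/K$ and an $\cO$-algebra homomorphism $\rho:B\to L$ such that
\[ \rho(q)\neq 0,\qquad h(\rho\bt)\leq\eta,\qquad e_w(L\vert K)\in\Sigma\ \text{ for all } w\mid v. \]
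\end{lmm}

\begin{proof}
If $M=0$, take $L=E$. Assume that $M\geq 1$. Let $\pi$ be a uniformizer of $\cO$, let $k_v$ be its residue field, and put $Y=\Spec B$. The scheme $Y$ is normal and finite over $\A^M_\cO$. Its reduced special fibre $Y_0$ has pure dimension $M$, and the components of $Y_0$ correspond to the extensions of the Gauss absolute value.

Since $k_v$ is perfect, there is a dense open set $U\subset Y_0$ that is smooth over $k_v$. After shrinking $U$, we may assume that in a neighbourhood in $Y$ of each point of $U$:
\begin{itemize}
\item the ideal of $Y_0$ is generated by one element $\varpi$;
\item $\pi$ is a unit times $\varpi^e$, for some $e\in\Sigma$;
\item $q$ is a unit times a power of $\varpi$.
\end{itemize}

Choose generators $b_0=1,b_1,\dots,b_r$ of the $\cO[\bt]$-module $B$, including the $t_i$ among them. Write
\begin{equation} \label{eq table}
b_jb_l=\sum_{n}P_{jln}(\bt)\,b_n,
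\end{equation}
where the $P_{jln}\in\cO[\bt]$ have degree at most $c$, with $c\geq 1$. Fix an integer $m>c$. Let $\mathcal{P}$ be the affine space over $\cO$ with coordinates $\tau_{ij}$, for $1\leq i\leq M$ and $0\leq j\leq r$. Define $I\subset Y\times_\cO\mathcal{P}$ by the vanishing of the functions
\[ \Phi_i=t_i^m-\sum_{j=0}^r\tau_{ij}b_j\qquad(1\leq i\leq M). \]
Solving for the $\tau_{i0}$ shows that $I\simeq Y\times\A^{Mr}$. On $I$, the relations $t_i^mb_l=\sum_j\tau_{ij}b_jb_l$ and \eqref{eq table} lower the degree in $\bt$. So $I\to\mathcal{P}$ is finite. It is surjective on generic fibres, as these have the same dimension.

Call a geometric point $(z,\tau)$ of the special fibre of $I$ \textit{good} if $z\in U$ and the differentials of $\Phi_1(\cdot,\tau),\dots,\Phi_M(\cdot,\tau)$ are independent in the cotangent space of $U$ at $z$. This is an open condition. The $db_j$ span this cotangent space and the $\tau_{ij}$ with $j\geq 1$ are free, so the good points are dense. The other points form a closed set of dimension less than $M(r+1)$. Its image in $\mathcal{P}_{k_v}$ therefore lies in the zero set of a non-zero polynomial $\Theta\in k_v[\tau]$.

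Choose positive integers $n_{ij}$ such that the one-variable polynomial $\Theta\big((T^{n_{ij}})_{i,j}\big)$ is non-zero. Then choose a prime $\ell\neq p$ such that none of its roots has multiplicative order $\ell$. Let $\nu\in\bar{K}$ be a root of unity of order $\ell$, put $K'=K(\nu)$ and specialize $\tau_{ij}=\nu^{n_{ij}}$. The fibre of $I$ above this $K'$-point of $\mathcal{P}$ is finite and non-empty. We take for $\rho:B\to L$ one of its points, where $L\supset K'$ is the residue field.

Let $v'$ be any place of $K'$ above $v$, with local ring $\cO'$. It is unramified over $v$. Let $Z\subset Y_{\cO'}$ be the fibre of $I$ above $\tau\in\mathcal{P}(\cO')$. It is finite over $\cO'$. The reduction of $\nu$ at $v'$ has order $\ell$, so all closed points of $Z$ are good. At such a point, the local ring of $Y_{\cO'}$ has dimension $M+1$ and its maximal ideal is generated by $\varpi,\Phi_1,\dots,\Phi_M$. Hence the local ring of $Z$ is a discrete valuation ring with uniformizer $\varpi$. In this ring, $q$ is non-zero and the valuation of $\pi$ belongs to $\Sigma$.

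In particular, $Z$ is the normalization of $\cO'$ in its generic fibre, and every place of $L$ above $v'$ comes from a closed point of $Z$. This proves that $\rho(q)\neq 0$ and that $e_w(L\vert K)\in\Sigma$ for all $w\mid v$.

It remains to bound the height. For any place $w$ of $L$, put $T_w=\max\{1,|\rho t_1|_w,\dots,|\rho t_M|_w\}$. Taking $j=l$ in \eqref{eq table} gives $\max_j|\rho b_j|_w\leq C_wT_w^c$. Here $C_w\geq 1$ depends only on the $P_{jln}$ and on the place of $K$ below $w$, and it equals $1$ for almost all places. As the $\tau_{ij}$ are roots of unity, the equations $\Phi_i=0$ yield $m\,h(\rho\bt)\leq c\,h(\rho\bt)+C$, with $C$ independent of $m$. It suffices to take $m$ large.
\end{proof}

\section{Proofs of Theorems \ref{thm main} and \ref{thm poly}}

In Theorem \ref{thm main}, $(2)$ trivially implies $(1)$, and $(1)$ implies $(3)$ by Lemma \ref{lmm easy}. In the next two subsections, we assume $(3)$ and fix a non-constant form $Q$ over $K$. Every proper subvariety of $\bbP^N_{\bar K}$ lies in the zero set of such a form. So $(2)$ follows from the next statement.

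\begin{prop} \label{prop points}
There is $C>0$ such that, for every large integer $n$, some $P\in\bbP^N(\bar{K})$ with ramification in $\Sigma$ satisfies $Q(P)\neq 0$ and $0<\hat{h}_\phi(P)\leq Cn^2d^{-n}$.
\end{prop}

Here is the idea. The $n$-th preimages of a point of $J_\phi$ have ramification indices in $\Sigma$. For a well-chosen point, this survives a perturbation of size $p^{-k}$ with $k=O(n^2)$. By Section \ref{s fg}, such a precision can be reached with height $O(k)$. Taking an $n$-th preimage divides this height by $d^n$.

\subsection{Perturbing a fibre}

The Jacobian determinant $\mathrm{Jac}(F)$ is a non-zero form, because $F$ is finite and the characteristic is $0$. Let $\Delta$ be a scalar multiple of $\mathrm{Jac}(F)\,X_0X_1Q$ with $\|\Delta\|=1$, and let $\xi\in J_\phi$ be given by Proposition \ref{prop orbit}. By $(3)$, the field $\cH=\cH(\xi)$ is discretely valued.

\begin{lmm} \label{lmm perturb}
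There is an integer $c\geq 1$ with the following property. Let $n\geq 1$, put $k=cn(n+1)$, and let $b\in\cH^{N+1}$ be a vector of norm $1$ lifting the tautological representative of $\xi$. Let $y$ be a vector over a finite unramified extension $\cH_1$ of $\cH$ such that $\|y-b\|\leq p^{-k}$. Then $y_0y_1\neq 0$. Moreover, every $z\in\phi^{-n}([y])$ satisfies $Q(z)\neq 0$ and
\[ \left[\,|\cH_1(z)^\times|:|K_v^\times|\,\right]\in\Sigma. \]
\end{lmm}

\begin{proof}
Let $x\in F^{-j}(b)$ be a vector over $\bar{\cH}$, with $0\leq j\leq n$. By \eqref{eq null}, we have $1\leq\|x\|\leq R$, where $R=c_F^{-1/(d-1)}$. The point $[x]$ induces an element of $\phi^{-j}(\xi)$. By Proposition \ref{prop orbit} and Cramer's rule, there is a constant $C_1>0$, independent of $n$, $b$ and $x$, such that
\[ |\Delta(x)|\geq p^{-C_1n}\qquad\text{and}\qquad\|DF(x)^{-1}\|\leq p^{C_1n}. \]
Put $\theta=p^{-cn}$, where $c$ is so large that $p^{C_1n}R^{d+\deg\Delta}\theta<1$ for all $n\geq 1$. We claim that:
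\begin{enumerate}
\item[(i)] $\Delta$ does not vanish on the ball $\|x'-x\|\leq\theta$;
\item[(ii)] if $\|y'-F(x)\|\leq\theta^2$, then this ball contains exactly one $x'$ with $F(x')=y'$, and $\|x'-x\|\leq\|y'-F(x)\|/\theta$.
\end{enumerate}
Indeed, $\Delta$ is $R^{\deg\Delta}$-Lipschitz on the ball, which gives (i). Write $F(x+u)=F(x)+DF(x)u+\mathcal{R}(u)$. The remainder $\mathcal{R}$ is $R^d\theta$-Lipschitz on $\|u\|\leq\theta$. So $u\mapsto DF(x)^{-1}(y'-F(x)-\mathcal{R}(u))$ is a contraction of this ball, which gives (ii).

We have $\|y-b\|\leq\theta^{n+1}$. Using (ii) inductively, we obtain maps $x\mapsto x'$ from $F^{-j}(b)$ to $F^{-j}(y)$, for $0\leq j\leq n$, that commute with $F$ and satisfy $\|x'-x\|\leq\theta^{n+1-j}$. They are injective, by induction and the uniqueness in (ii). The set $F^{-j}(b)$ has $d^{j(N+1)}$ elements, since $F^j$ is \'etale at each of them. So these maps are bijective. By (i), $\Delta$ vanishes neither at $y$ nor on $F^{-n}(y)$. This proves the two non-vanishing statements.

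Write $z=[x']$ with $x\in F^{-n}(b)$. By (ii), $x'$ is the only element of $F^{-n}(y)$ such that $\|F^i(x')-F^i(x)\|\leq\theta$ for $0\leq i<n$. The bijection $x\mapsto x'$ therefore commutes with $\Gal(\bar{\cH}/\cH_1)$ and with multiplication by $d^n$-th roots of unity. If $\sigma\in\Gal(\bar{\cH}/\cH_1)$ fixes $[x]$, then $\sigma x=\epsilon x$ for a scalar $\epsilon$. We have $\epsilon^{d^n}=1$, because $F^n(\sigma x)=b$. Hence $\sigma x'=\epsilon x'$, and we conclude that $\cH_1(z)\subset\cH_1([x])$.

Finally, $\cH([x])=\cH(\xi')$, where $\xi'\in\phi^{-n}(\xi)$ is the point induced by $[x]$. It belongs to $J_\phi$ by Lemma \ref{lmm invariance}, so $e(\xi')\in\Sigma$. The extension $\cH_1([x])/\cH([x])$ is unramified. Thus the index of $|K_v^\times|$ in $|\cH_1(z)^\times|$ divides $e(\xi')$.
\end{proof}

\subsection{Proof of Proposition \ref{prop points}}

Let $n$, $k$ and $b$ be as in Lemma \ref{lmm perturb}. Lemma \ref{lmm approx} provides $K(\bt)\subset E_0\subset\cH$, a ring $S$ and elements $u,a_0,\dots,a_N\in S$. Replacing $b$ by $ub$, we may assume that $|a_i-b_i|\leq p^{-k}$ for all $i$. Lemma \ref{lmm height} attaches a polynomial $G_i\in S[Y]$ to each $a_i$, and we choose $\eta>0$ suitable for all of them.

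In an algebraic closure of $E_0$, pick a root $r_i$ of each $G_i$. Set
\[ \lambda=1+p^{3k},\qquad y=(\lambda r_0,r_1,\dots,r_N). \]
The factor $\lambda$ will prevent our point from being preperiodic. Under any $E_0$-embedding into $\bar{\cH}$, Lemma \ref{lmm height}$(1)$ shows that $y$ becomes a vector over an unramified extension of $\cH$ with $\|y-b\|\leq p^{-k}$. In particular $y\neq 0$. Choose $z\in\phi^{-n}([y])$ and put $E=E_0(r_0,\dots,r_N,z)$.

By Lemma \ref{lmm approx}$(1)$, every extension to $E$ of the Gauss absolute value is induced by an $E_0$-embedding of $E$ into $\bar{\cH}$. By Lemma \ref{lmm perturb}, all these extensions have ramification index in $\Sigma$. The same lemma gives $r_0r_1\neq 0$ and $Q(z)\neq 0$.

Let $B$ be the integral closure of $\cO[\bt]$ in $E$. It contains $S$ and the $r_i$. Choose homogeneous coordinates $\tilde{z}\in B^{N+1}$ for $z$, and apply Lemma \ref{lmm spec} with $q=r_0r_1Q(\tilde{z})$. We get a homomorphism $\rho:B\to L$. Since $\rho(q)\neq 0$, the points $P=[\rho\tilde{z}]$ and $[\rho y]$ are well defined, and $Q(P)\neq 0$. The proportionality of $F^n(\tilde{z})$ and $y$ is preserved by $\rho$, so $\phi^n(P)=[\rho y]$. As $K(P)\subset L$, the point $P$ has ramification in $\Sigma$.

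Lemma \ref{lmm height}$(2)$ gives $h(\rho r_i)\leq k\log p+2$ for all $i$. On the one hand,
\[ h([\rho y])\leq\log\lambda+(N+1)(k\log p+2). \]
On the other hand,
\[ h([\rho y])\geq h(\lambda\,\rho r_0/\rho r_1)\geq\log\lambda-2(k\log p+2)\geq k\log p-4. \]
Now $k=cn(n+1)$, and $d^n\hat{h}_\phi(P)=\hat{h}_\phi([\rho y])=h([\rho y])+O(1)$, where the implied constant depends only on $\phi$. For large $n$, this quantity is positive and at most $Cn^2$. This proves Proposition \ref{prop points}, and with it Theorem \ref{thm main}. \qed

\subsection{Proof of Theorem \ref{thm poly}}

In this subsection, we work on the Berkovich line over $\C_v$ and use the basic theory in \cite[Chapter 10]{BR10}. We write $\zeta_{a,r}$ for the supremum seminorm on the disc $|X-a|\leq r$, and $\preceq$ for the usual partial order. Let $J$ be the Julia set of $\phi$ over $\C_v$. It maps onto $J_\phi$, and it is the boundary of the filled Julia set $\mathcal{K}_\phi$. Every point of $\mathcal{K}_\phi$ lies below a point of $J$, and every point below a point of $\mathcal{K}_\phi$ lies in $\mathcal{K}_\phi$.

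In case (a), $J=\{\zeta_{a,r}\}$ with $a\in K_v^{nr}$ and $r\in|K_v^\times|$, so assertion $(3)$ of Corollary \ref{cor line} is false. In case (b), its assertion $(1)$ is false, since $\phi$ has infinitely many periodic points. In both cases, the Bogomolov property fails.

Conversely, assume that it fails. Let $\mathbb{L}\subset\C_v$ be the completion of $K_v^{nr}$. By equidistribution, $J$ lies in the closure of $\mathbb{L}$. Hence
\begin{equation} \label{eq values}
\zeta(X-a)\in|K_v|\qquad\text{for all } \zeta\in J \text{ and } a\in\mathbb{L}.
\end{equation}
If $J\subset\mathbb{L}$, then $\mathcal{K}_\phi=J$. So all finite periodic points lie in $\mathbb{L}\cap\overline{K_v}=K_v^{nr}$. As they form a set stable under $\Gal(\bar{K}/K)$, we get (b).

Otherwise, take $\xi\in J\setminus\mathbb{L}$. Since $\mathbb{L}$ is complete, $r=\inf_{a\in\mathbb{L}}\xi(X-a)$ is positive. By \eqref{eq values}, it lies in $|K_v^\times|$ and is attained at some $a$, so $\xi\preceq\zeta_{a,r}$. The residue field of $\mathbb{L}$ is algebraically closed. Each open disc of radius $r$ inside $|X-a|\leq r$ therefore has a centre in $\mathbb{L}$, and cannot contain $\xi$. Thus $\xi=\zeta_{a,r}$.

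Let $\pi$ be a uniformizer of $K_v$, and let $\zeta\in J$ satisfy $\zeta(X-a)<r/|\pi|$. By \eqref{eq values}, we have $\zeta\preceq\xi$. The points strictly below $\xi$ lie in open discs contained in $\mathcal{K}_\phi$, hence not in $J$. So $\zeta=\xi$. This shows that $\xi$ is isolated in $J$, and is thus an atom of the equilibrium measure. By \cite[Th\'eor\`eme E]{FRL10}, $\phi$ has potentially good reduction and $J=\{\xi\}$. We may choose $a\in K_v^{nr}$. An affine conjugation over $K_v^{nr}$ then moves $\xi$ to the Gauss point, and the resulting polynomial has good reduction. This is (a). \qed

\section{Proof of Theorem \ref{thm abel}}

Assertion $(1)$ implies $(2)$ and $(3)$ by definition. We first show that each of these implies $(4)$, and then that $(4)$ implies $(1)$.

\subsection{A subvariety with good reduction}

Let $B\neq 0$ be an abelian subvariety of $A$ defined over $K$, with good reduction at $v$. Let $\ell\neq p$ be a prime. Multiplication by $\ell^n$ is finite \'etale on the smooth proper model of $B$ at $v$. Every preimage under $[\ell^n]$ of a point of $B(K^{nr,v})$ is therefore in $B(K^{nr,v})$. Applied to the origin, this shows that $(3)$ fails.

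The torsion subgroup of $B(K_v)$ is finite, so its complement is open and non-empty. By a theorem of Moret-Bailly \cite[Th\'eor\`eme 1.3]{MB89}, there is a point of $B$, defined over a number field in which $v$ splits completely, all of whose conjugates lie in this open set. It is a non-torsion point of $B(K^{nr,v})$. As in \cite{P15, PS25}, dividing it by $\ell^n$ shows that $(2)$ fails too.

\subsection{Small points force good reduction}

Assume that $(1)$ fails. For $\varepsilon>0$, let $A_\varepsilon$ be the set of points of $A(K^{nr,v})$ of height less than $\varepsilon$. All these sets are infinite. Let $\mathcal{C}$ be the collection of irreducible closed subvarieties $X$ of $A_{\bar{K}}$ such that $X\cap A_\varepsilon$ is Zariski dense in $X$ for all $\varepsilon$.

The Zariski closure of $A_\varepsilon$ is independent of $\varepsilon$ when $\varepsilon$ is small, and its components belong to $\mathcal{C}$. One of them has positive dimension. If $X,X'\in\mathcal{C}$ and $\sigma\in\Gal(\bar{K}/K)$, then $X\pm X'$ and $\sigma X$ belong to $\mathcal{C}$.

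Among the members of $\mathcal{C}$ containing $0$, choose $B$ of maximal dimension. This dimension is positive. By maximality, $B-B=B$ and $B+\sigma B=B$ for all $\sigma$. So $B$ is a non-zero abelian subvariety defined over $K$. We claim that it has good reduction at $v$.

The set $B(K^{nr,v})$ contains a generic sequence whose height tends to $0$. By \cite{Y08}, the canonical measure $\mu$ on $B_{\C_v}^{an}$ is supported in the closure of $B(K_v^{nr})$. Let $\overline{\val}:B_{\C_v}^{an}\to\R^n/\Lambda$ be the tropicalization map, where $n$ is the torus rank. The direct image of $\mu$ is the Haar measure \cite[\S 7]{G10}. On the other hand, $\overline{\val}(B(K_v^{nr}))$ is finite, because the uniformization is defined over a finite extension of $K_v^{nr}$, which is discretely valued. Hence $n=0$.

So $B$ extends to an abelian scheme $\mathcal{B}$ over the valuation ring of a finite Galois extension $L/K_v^{nr}$. The measure $\mu$ is the Dirac mass at the point $\xi$ that reduces to the generic point of the special fibre $\mathcal{B}_0$. We show that the reductions of the points of $B(K_v^{nr})$ are Zariski dense in $\mathcal{B}_0$. Suppose not, and embed $\mathcal{B}$ in a projective space over $\cO_L$. There is a form $Q$ over $\cO_L$ whose reduction vanishes at all these reductions, but not on $\mathcal{B}_0$. The continuous function $|Q|/\|X\|^{\deg Q}$ is at most $|\pi_L|<1$ on $B(K_v^{nr})$, where $\pi_L$ is a uniformizer of $L$. But it equals $1$ at $\xi$, which lies in the closure of this set, a contradiction.

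The group $\Gal(L/K_v^{nr})$ acts on $\mathcal{B}_0$ by algebraic automorphisms, compatibly with the reduction map \cite[proof of Theorem 2]{ST68}. It fixes a Zariski dense set, so it acts trivially. For a prime $\ell\neq p$, the $\ell$-power torsion of $B$ is rational over $L$ and injects into $\mathcal{B}_0$. It is therefore rational over $K_v^{nr}$. By the criterion of N\'eron, Ogg and Shafarevich \cite[Theorem 1]{ST68}, $B$ has good reduction at $v$. Thus $(4)$ fails. \qed

\end{document}
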